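\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Monotone graph properties need $n^{10/7-o(1)}$ randomized queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of deciding a monotone property of a graph on $n$ vertices by adaptive queries to its adjacency matrix. A conjecture attributed to Yao and to Karp states that every nontrivial such property needs $\Omega(n^2)$ queries, even if the algorithm is randomized. The exponent in the best general lower bound has been $\frac43$ since the work of Hajnal [1991]. We prove a lower bound of $\Omega(n^{10/7}/\log^5 n)$, which holds also for algorithms that may err with probability $\frac13$. The proof takes the matching argument used for the clique query problem and extends it to the Fourier expansion of an arbitrary graph property. The conjectured quadratic bound remains open.
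\end{abstract}

\section{Introduction}

We consider the problem of deciding whether a graph has a given monotone property, when the graph can be examined only through queries. The vertex set is $V=\{1,\dots,n\}$, and $E$ denotes the set of all $N=\binom n2$ pairs of vertices. We identify the input graph with a vector $x\in\{0,1\}^E$. As in \cite{FF}, every member $e$ of $E$ is called an edge. It is positive if $x_e=1$ and negative otherwise. A query names an edge $e$, and the reply is $x_e$. The algorithm may toss coins, and may choose each query after seeing all earlier replies. Only queries are counted, and computation is free.

\begin{definition}
A graph property is a function $f:\{0,1\}^E\to\{0,1\}$ that is invariant under permutations of $V$. It is monotone if turning a negative edge into a positive one never decreases $f$, and nontrivial if it is not constant.
\end{definition}

\begin{definition}
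$R(f)$ is the least $q$ for which some randomized algorithm, on every input $x$, makes at most $q$ queries and outputs $f(x)$ with probability at least $\frac23$.
\end{definition}

\begin{remark}
Much of the literature counts the expected number of queries of algorithms that never err. By Markov's inequality this number is at least $R(f)/3$, so lower bounds on $R(f)$ apply to it as well.
\end{remark}

For deterministic algorithms, every nontrivial monotone graph property needs $\Omega(n^2)$ queries \cite{RV}. The conjecture of Yao and Karp, also known as the randomized Aanderaa--Karp--Rosenberg conjecture, says that coins do not change this.

A natural hard input is the random graph $G(n,p)$, where $p$ is the \emph{critical probability} of $f$, at which the property holds with probability $\frac12$. One then has to understand what a subquadratic number of adaptive queries can discover in a random graph. The clique query problem of Feige, Gamarnik, Neeman, R\'acz and Tetali \cite{FGNRT} asks this about large cliques. The impossibility results for that problem rest on a simple principle: $q$ queries contain at most $q^m$ matchings of size $m$, so few sets can have a matching among their queried edges. The difficulty is that the algorithm chooses where to query after seeing some of the answers. For two rounds and at most $n^{6/5}$ queries, Feige and Ferster \cite{FF} account for this advantage exactly. In this paper we prove a version of the matching principle that applies to all graph properties at once, with no limit on the number of rounds.

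\subsection{Previous results}

The following lower bounds were proved for algorithms that never err. Here $f$ is a nontrivial monotone graph property, and we assume that its critical probability $p$ is at most $\frac12$ (see Section \ref{sec_sym}).

\begin{enumerate}
\item For every $f$, Yao \cite{Yao} proved $\Omega(n\log^{1/12}n)$, King \cite{King} proved $\Omega(n^{5/4})$, and Hajnal \cite{Hajnal} proved $\Omega(n^{4/3})$. Chakrabarti and Khot \cite{CK} improved this to $\Omega(n^{4/3}\log^{1/3}n)$.
\item Friedgut, Kahn and Wigderson \cite{FKW} proved $\Omega(\min\{n/p,\ n^2/\log n\})$.
\item O'Donnell, Saks, Schramm and Servedio \cite{OSSS} proved $\Omega(n^{4/3}/p^{1/3})$.
\item For the property of containing a copy of a given graph, Gr\"oger \cite{Groger} proved $\Omega(n^{3/2})$.
\end{enumerate}

To the best of our knowledge, the bound of \cite{CK} is the best one known that holds for all $f$. The proofs in \cite{Hajnal,CK} use graph packing. The proof in \cite{OSSS} uses only the fact that all edges are equally likely to be queried. That fact alone cannot give more. Benjamini, Schramm and Wilson \cite{BSW} constructed balanced monotone functions of $N$ bits that can be evaluated on a random input while reading each bit with probability $N^{-1/3+o(1)}$.

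\section{Our Results}

Our main result is a polynomial improvement of the general lower bound.

\begin{theorem}\label{thm_main}
Every nontrivial monotone graph property $f$ on $n$ vertices satisfies
\[R(f)=\Omega\Big(\frac{n^{10/7}}{\log^5 n}\Big).\]
\end{theorem}

\begin{table}[ht]
\begin{center}
\begin{tabular}{|c||c c c c|c|}
\hline
Source & \cite{Yao} & \cite{King} & \cite{Hajnal,CK,OSSS} & Theorem \ref{thm_main} & Conjecture\\
Exponent of $n$ & $1$ & $1.25$ & $1.333\ldots$ & $1.428\ldots$ & $2$\\
\hline
\end{tabular}
\end{center}
\caption{Lower bounds that hold for all nontrivial monotone graph properties}
\end{table}

The main ingredient is a statement about arbitrary query algorithms in $G(n,p)$. A real function $g$ of the graph has a Fourier expansion, with one coefficient $\hat g(H)$ for every set $H$ of edges (see Section \ref{sec_sym}). Suppose that an algorithm queries a $\de$ fraction of the edges. If the queries are not adaptive, they contain a randomly placed copy of $H$ with probability at most $\de$, and with probability $O(\de^2)$ if $H$ contains two vertex-disjoint edges. We show that the second factor of $\de$ survives adaptivity.

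\begin{theorem}\label{thm_two}
Let $n^{-1/3}\le p\le\frac12$ and $\de\ge n^{-2/3}$. Let $\cT$ be the transcript of an algorithm that makes $\de N$ adaptive queries to $G(n,p)$. Let $g$ be a real function that is invariant under permutations of $V$ and has degree at most $k\le n^{1/6}$. Suppose that $\hat g(H)=0$ unless $H$ contains two vertex-disjoint edges. Then
\[\E\big[\E[g\mid\cT]^2\big]=O\Big(\frac{\de^2k^4\log^5n}{p^2}\Big)\cdot\E[g^2].\]
\end{theorem}

The two theorems are connected as follows. For an algorithm with $q=\de N$ queries, the argument of \cite{OSSS} gives $\de\sqrt{pq}=\Omega(1)$. We apply that argument after fixing all but a random $\eps$ fraction of the edges. This gains a factor of $\eps$, unless the fixed edges guide the algorithm to the influential edges that remain. The amount of guidance is a sum over sets $H$ of roughly at most $1/\eps$ edges. We bound the contribution of stars and triangles directly, and Theorem \ref{thm_two} bounds all the rest. As a result we can take $\eps\approx(\de/p^2)^{1/4}$, and up to logarithmic factors the inequality becomes $\de^{7/4}n=\Omega(1)$.

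Theorem \ref{thm_main} falls short of the conjecture. The proof stops where it does because of the factor $p^{-2}$ in Theorem \ref{thm_two}. An algorithm can read all edges at one vertex and then spend its whole budget inside the neighborhood of that vertex, which spans only about $p^2N$ edges. For $p<\sqrt\de$ we have nothing better than the bound of \cite{OSSS}, and the two bounds meet at $p=n^{-2/7}$.

\section{Related Work}

For deterministic algorithms, the constant in the bound of Rivest and Vuillemin \cite{RV} was raised to $\frac13-o(1)$ by Scheidweiler and Triesch \cite{ST}. Kahn, Saks and Sturtevant \cite{KSS} showed that all $N$ queries are needed when $n$ is a prime power. For quantum algorithms, Aaronson, Ben-David, Kothari, Rao and Tal \cite{ABKRT} proved the optimal general lower bound of $\Omega(n)$.

Matchings in the graph of queries were used to bound the number of cliques that an algorithm can find by Conlon, Fox, Grinshpun and He \cite{CFGH}, and in the work on the clique query problem \cite{FGNRT,ABHM,FF,CP}. These arguments count copies of one graph, so all terms are nonnegative. In Theorem \ref{thm_two} the terms have signs, and most of the work is in showing that an adaptive algorithm cannot line the signs up.

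We use several ideas from the analysis of Boolean functions. Lemma \ref{lem_os} is the inequality of O'Donnell and Servedio \cite{OS}, and Lemma \ref{lem_osss} is the inequality of \cite{OSSS} applied to a random restriction. Schramm and Steif \cite{SS} showed that a function computed with small query probabilities has little Fourier weight on low levels. Corollary \ref{cor_ss} is a form of their theorem, and the orthogonality argument in Lemma \ref{lem_exit} is adapted from their proof. Theorem \ref{thm_two} can be viewed as a second order version of their theorem for functions of graphs. Lemma \ref{lem_weight} is a weighted square function inequality, proved by the standard method of special functions (see, e.g., \cite{BO}). We give proofs of all these statements in the forms that we need.

\section{Preliminaries}

Logarithms are in base 2, and $L=\log n$. We assume that $n$ is sufficiently large, and write $A\lesssim B$ if $A\le CB$ for an absolute constant $C$. For a set $H$ of edges and an edge $e$, we write $H+e$ for $H\cup\{e\}$. Two edges are \emph{disjoint} if they have no common vertex. The set of edges at a vertex $u$ is $E_u$, the restriction of $x$ to $E_u$ is $x_u$, and $d_u$ is the number of positive edges in $E_u$. A \emph{star} is a subset of some $E_u$.

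\subsection{Symmetric algorithms and the Fourier expansion}\label{sec_sym}

Throughout, the input $x$ is drawn from $G(n,p)$ with $0<p\le\frac12$. Let $\chi_e=(x_e-p)/\sqrt{p(1-p)}$ and $\chi_H=\prod_{e\in H}\chi_e$. Note that
\begin{equation}\label{eq_chi}
1+\chi_e^2\le 1/p .
\end{equation}
The functions $\chi_H$ form an orthonormal basis, so every real function of $x$ can be written as $h=\sum_{H\subseteq E}\hat h(H)\chi_H$. Its degree is the largest $|H|$ with $\hat h(H)\ne0$, and $\|h\|^2=\E[h^2]$. We write
\[\partial_Xh=\sum_{H\supseteq X}\hat h(H)\chi_{H\setminus X},\qquad T_\theta h=\sum_H\theta^{|H|}\hat h(H)\chi_H .\]
For $0\le\theta\le1$, the operator $T_\theta$ averages over resampling each edge independently with probability $1-\theta$. In particular it preserves means and nonnegativity. We call $h$ \emph{invariant} if it is invariant under permutations of $V$.

We consider algorithms that make exactly $q=\de N$ distinct queries $e_1,\dots,e_q$. Let $J_t=\{e_1,\dots,e_t\}$ and $J=J_q$. The transcript $\cT_t$ consists of all coins of the algorithm and the first $t$ answers, and $\cT=\cT_q$. The edge $e_t$ is determined by $\cT_{t-1}$. Given $\cT_t$, the edges outside $J_t$ are still independent, and each is positive with probability $p$.

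We assume that the algorithm is \emph{symmetric}, meaning that it begins by relabeling the vertices uniformly at random. This affects neither its guarantee for a graph property nor the quantity bounded in Theorem \ref{thm_two}. Define
\[a_e(x)=\PP(e\in J\mid x),\qquad S=\sum_{e}a_e\chi_e=\E\Big[\sum_{t\le q}\chi_{e_t}\ \Big|\ x\Big].\]
By symmetry, $\E[a_e]=\de$. Whether $e$ is queried is decided before $x_e$ is seen, so $a_e$ does not depend on $x_e$. The terms $\chi_{e_t}$ are martingale differences of variance 1. Therefore
\begin{equation}\label{eq_S}
\hat S(H)=\sum_{e\in H}\hat a_e(H\setminus\{e\}),\qquad \|S\|^2\le\E\Big[\Big(\sum_t\chi_{e_t}\Big)^2\Big]=q .
\end{equation}

When a nontrivial monotone graph property $f$ is under discussion, $p$ is its critical probability, so $\E[f]=\frac12$. We may assume $p\le\frac12$, because the property $1-f(\mathbf 1-x)$ has the same query complexity and has critical probability $1-p$. We say that the algorithm \emph{computes} $f$ if on every input its output $\psi\in\{0,1\}$ differs from $f(x)$ with probability at most $n^{-20}$. By taking a majority of repetitions, there is such an algorithm with $O(R(f)L)$ queries. Monotonicity gives $0\le\partial_ef\le1$.

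\subsection{Two known inequalities}

In this subsection $f$ is a nontrivial monotone graph property, and the algorithm computes $f$.

\begin{lemma}\label{lem_os}
$\sum_e\hat f(\{e\})\le2\sqrt q$.
\end{lemma}
\begin{proof}
We have $\sum_e\hat f(\{e\})=\E[f\sum_e\chi_e]\le\E[\psi\sum_e\chi_e]+n^{-20}\sqrt N$. Edges that were not queried contribute nothing to the last expectation. Hence it equals $\E[\psi\sum_t\chi_{e_t}]\le\sqrt q$.
\end{proof}

\begin{lemma}\label{lem_osss}
Let $0<\eps\le1$ and $\theta=1-\eps$. Define
\[Q_\theta=\sum_e\E[a_e\cdot T_\theta\partial_ef]=\sum_{H\ne\emptyset}\theta^{|H|-1}\hat f(H)\hat S(H).\]
Then
\[\sum_{H\neq\emptyset}(1-\theta^{|H|})\hat f(H)^2\le2\eps\sqrt p\,Q_\theta+n^{-20}.\]
\end{lemma}
\begin{proof}
The two expressions for $Q_\theta$ agree by \eqref{eq_S}. Put each edge in a set $A$ independently with probability $\eps$, and let $\rho$ consist of $A$ and the values of $x$ outside $A$. Condition on $\rho$.

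Let $y_t$ be obtained from $x$ by giving fresh independent values to the edges of $J_t\cap A$, using the same fresh values for all $t$. Given $\cT_t$, the coordinates of $y_t$ in $A$ are independent with their original distribution. In particular, $y_q$ is independent of $\psi$. Moreover, $y_t$ is obtained from $y_{t-1}$ by resampling $e_t$ if $e_t\in A$, and equals $y_{t-1}$ otherwise. Resampling $e$ changes the monotone function $f$ with probability $2\sqrt{p(1-p)}\,\E[\partial_ef\mid\rho]$. Hence
\begin{align*}
\mathrm{Cov}(\psi,f\mid\rho)&=\E[\psi\cdot(f(y_0)-f(y_q))\mid\rho]\le\sum_t\PP(f(y_{t-1})\ne f(y_t)\mid\rho)\\
&\le2\sqrt p\sum_{e\in A}\E[a_e\mid\rho]\,\E[\partial_ef\mid\rho].
\end{align*}
The left hand side is at least $\mathrm{Var}(f\mid\rho)-n^{-20}$. Now average over $\rho$. The average of $\mathrm{Var}(f\mid\rho)$ is $\sum_H\PP(H\cap A\ne\emptyset)\hat f(H)^2$. The average of the term of an edge $e$ is
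\[\sum_{H\not\ni e}\PP(e\in A,\ H\cap A=\emptyset)\,\hat a_e(H)\hat f(H+e)=\eps\,\E[a_e\cdot T_\theta\partial_ef].\qedhere\]
\end{proof}

Taking $\eps=1$ gives $Q_0=\de\sum_e\hat f(\{e\})$. As $f$ has variance $\frac14$, the two lemmas recover the bound of \cite{OSSS}:
\begin{equation}\label{eq_old}
1\lesssim\de\sqrt{pq}.
\end{equation}

\subsection{Queries at a single vertex}

Let $q_u=|J\cap E_u|$. By symmetry $\E[q_u]=\de(n-1)$. An algorithm may try to concentrate its queries on vertices of a particular degree. The next lemma, which is proved in Appendix \ref{app_load}, limits how well it can do so. Call an integer $s$ \emph{$z$-typical} if $|s-p(n-1)|\le z\sqrt{p(n-1)}$.

\begin{lemma}\label{lem_load}
Let $p\ge n^{-1/3}$, $\de\ge n^{-2/3}$ and $1\le z\le n^{1/4}$. For every vertex $u$ and every $z$-typical $s$,
\[\E[q_u\mid d_u=s]\lesssim Lz^2\de n .\]
\end{lemma}

In this range of parameters, every $z$-typical $s$ equals $(1+o(1))pn$. By the Chernoff bound, $d_u$ fails to be $z$-typical with probability at most $2e^{-z^2/3}$.

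\subsection{A weighted martingale inequality}

The second moment of a martingale is the sum of the second moments of its increments. We need a similar bound when the outcome is weighted by an event that the algorithm controls, such as whether a given edge is eventually queried. A \emph{weight} is a random variable $W$ that is determined by $\cT$ and satisfies $n^{-2}\le W\le2$. The following lemma is proved in Appendix \ref{app_weight}.

\begin{lemma}\label{lem_weight}
Let $W$ be a weight, and let $c_t$ be determined by $\cT_{t-1}$ for every $t$. Then
\[\E\Big[W\Big(\sum_{t\le q}c_t\chi_{e_t}\Big)^2\Big]\lesssim L\cdot\E\Big[W\sum_{t\le q}(1+\chi_{e_t}^2)c_t^2\Big].\]
\end{lemma}

\section{Lower Bounds}

\subsection{Partially queried sets}

We follow the Fourier expansion of a function while the algorithm runs. At time $t$, a set $H$ splits into a queried part $F=H\cap J_t$ and an unqueried part $B$. For a function $h$ and a family $\cG$ of sets of edges, define
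\[\Psi_t(h,\cG)=\sum_{B\subseteq E\setminus J_t}\Big(\sum_{F\in\cG,\ F\subseteq J_t}\hat h(F\cup B)\chi_F\Big)^2 .\]
This is the second moment, given $\cT_t$, of the part of $h$ whose queried part lies in $\cG$. Suppose that the indicator function of $\cG$ is a signed sum of the indicator functions of boundedly many families $\cG_i$. Then Cauchy--Schwarz gives $\Psi_t(h,\cG)\lesssim\sum_i\Psi_t(h,\cG_i)$.

The first lemma bounds what the algorithm learns about $g$ by looking at the moment at which the queried part leaves a given family.

\begin{lemma}\label{lem_exit}
Let $\cF$ be a family that contains $\emptyset$ and is closed under taking subsets, and let $\cG_e=\{F\in\cF: F+e\notin\cF\}$. If $g$ has degree at most $k$ and $\hat g$ vanishes on $\cF$, then
\[\E\big[\E[g\mid\cT]^2\big]\le k\cdot\E\Big[\sum_{t\le q}\Psi_{t-1}(\partial_{e_t}g,\cG_{e_t})\Big].\]
\end{lemma}
\begin{proof}
For $1\le t\le q$ and $0\le r<k$, let $D_{t,r}$ be the sum of $\hat g(H)\chi_H$ over the sets $H$ with $H\cap J_{t-1}\in\cF$, $H\cap J_t\notin\cF$ and $|H\setminus J_t|=r$. A set $H$ with $\hat g(H)\neq0$ that appears in none of these sums has $H\cap J\in\cF$. It therefore contains an edge that was not queried, and $\E[\chi_H\mid\cT]=0$. Hence $\E[g\mid\cT]=\E[\sum_{t,r}D_{t,r}\mid\cT]$.

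Fix $r$ and $t<t'$, and condition on $\cT_{t'-1}$. As polynomials in the variables $\chi_e$ with $e\notin J_{t'-1}$, the function $D_{t,r}$ has degree at most $r$, whereas $D_{t',r}$ is homogeneous of degree $r+1$. Thus $\E[D_{t,r}D_{t',r}]=0$. By Jensen's inequality, followed by Cauchy--Schwarz over the $k$ values of $r$,
\[\E\big[\E[g\mid\cT]^2\big]\le k\sum_r\E\Big[\Big(\sum_tD_{t,r}\Big)^2\Big]=k\sum_{t,r}\E[D_{t,r}^2].\]
Finally, $\sum_r\E[D_{t,r}^2\mid\cT_{t-1}]=\Psi_{t-1}(\partial_{e_t}g,\cG_{e_t})$.
\end{proof}

\begin{corollary}\label{cor_ss}
If $\E[g]=0$ and $g$ has degree at most $k$, then $\E[\E[g\mid\cT]^2]\le\de k^2\|g\|^2$.
\end{corollary}
\begin{proof}
Take $\cF=\{\emptyset\}$. Then $\Psi_{t-1}(\partial_eg,\cG_e)\le\|\partial_eg\|^2$. Each edge is queried with probability $\de$, and $\sum_e\|\partial_eg\|^2\le k\|g\|^2$.
\end{proof}

The second lemma removes the last queried edge from the sets in $\cG$, at the cost of a factor $L$. For a set $X$ of edges let $\cG/X=\{F: F\cap X=\emptyset,\ F\cup X\in\cG\}$.

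\begin{lemma}\label{lem_peel}
Let $W$ be a weight and let $\tau\le q$ be a stopping time. If $\emptyset\notin\cG$, then
\[\E[W\Psi_\tau(h,\cG)]\lesssim L\cdot\E\Big[W\sum_{t\le q}(1+\chi_{e_t}^2)\Psi_{t-1}(\partial_{e_t}h,\cG/e_t)\Big].\]
\end{lemma}
\begin{proof}
For a set $B$ of edges, define
\[c_t^B=\mathbf 1[t\le\tau]\cdot\mathbf 1[B\cap J_t=\emptyset]\sum_{F\in\cG/e_t,\ F\subseteq J_{t-1}}\hat h(F\cup B+e_t)\chi_F .\]
This is determined by $\cT_{t-1}$. Suppose that $B\cap J_\tau=\emptyset$. Grouping the sets of $\cG$ by their last queried edge shows that the term of $B$ in $\Psi_\tau(h,\cG)$ is $(\sum_tc_t^B\chi_{e_t})^2$. Hence $\Psi_\tau(h,\cG)\le\sum_B(\sum_tc_t^B\chi_{e_t})^2$. Apply Lemma \ref{lem_weight} to each $B$, and use $\sum_B(c_t^B)^2\le\Psi_{t-1}(\partial_{e_t}h,\cG/e_t)$.
\end{proof}

Lemma \ref{lem_peel} can be iterated. For an edge $e$, let $\tau(e)=t-1$ if $e=e_t$, and let $\tau(e)=q$ if $e\notin J$. This is a stopping time. By \eqref{eq_chi}, the term with $e_t=e$ in the lemma is at most
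\begin{equation}\label{eq_iterate}
p^{-1}\,\Psi_{\tau(e)}(\partial_eh,\cG/e),
\end{equation}
and the lemma applies to this expression as long as $\emptyset\notin\cG/e$.

\subsection{Sets with two disjoint edges}

\begin{proof}[Proof of Theorem \ref{thm_two}]
Assume that $\|g\|=1$. Let $\cF$ be the family of sets in which no two edges are disjoint. Its members are the stars and the triangles, and $\hat g$ vanishes on it. The family $\cG_e$ of Lemma \ref{lem_exit} consists of the stars and triangles that contain an edge disjoint from $e$. Define the weights $W_e=\mathbf 1[e\in J]+n^{-2}$. On every run of the algorithm,
\begin{equation}\label{eq_W}
\sum_eW_e\le2q .
\end{equation}
Split $\cG_e$ into the family $\cG'_e$ of triangles that have no vertex in $e$, and the family $\cG''_e$ of its remaining members. By Lemma \ref{lem_exit},
\[\E\big[\E[g\mid\cT]^2\big]\lesssim k(\Sigma'+\Sigma''),\]
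where
\[\Sigma'=\sum_e\E[W_e\Psi_{\tau(e)}(\partial_eg,\cG'_e)],\qquad\Sigma''=\sum_e\E[W_e\Psi_{\tau(e)}(\partial_eg,\cG''_e)].\]
We show that both sums are $O(\de^2k^3L^5/p^2)$.

The invariance of $g$ gives two estimates. There are $\Theta(n^4)$ pairs of disjoint edges $e,e'$, all equivalent under permutations of $V$, and a set of at most $k$ edges contains at most $k^2$ of them. Similarly, there are $\Theta(n^5)$ pairs of an edge $e$ and a triangle $\Delta\in\cG'_e$, and such a set contains at most $k^3$ of them. Hence
\begin{equation}\label{eq_spread}
\|\partial_{\{e,e'\}}g\|^2\lesssim k^2/n^4,\qquad\|\partial_{\Delta+e}g\|^2\lesssim k^3/n^5 .
\end{equation}

\paragraph*{Bounding $\Sigma'$.}
Apply Lemma \ref{lem_peel} three times, using \eqref{eq_iterate} after the first two applications. What remains is the family $\{\emptyset\}$, and $\Psi_t(h,\{\emptyset\})\le\|h\|^2$. We get
\[\E[W_e\Psi_{\tau(e)}(\partial_eg,\cG'_e)]\lesssim\frac{L^3}{p^2}\,\E\Big[W_e\sum_t(1+\chi_{e_t}^2)\sum_{\Delta\in\cG'_e,\ \Delta\ni e_t}\|\partial_{\Delta+e}g\|^2\Big].\]
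The innermost sum has fewer than $n$ terms, so by \eqref{eq_spread} it is $O(k^3/n^4)$. Sum over $e$ using \eqref{eq_W}, and then use $\E[\sum_t(1+\chi_{e_t}^2)]=2q$. This gives
\[\Sigma'\lesssim\frac{L^3q^2k^3}{p^2n^4}\lesssim\frac{\de^2k^3L^3}{p^2}.\]

\paragraph*{Reducing $\Sigma''$ to an edge disjoint from $e$.}
A member of $\cG''_e$ may be a large star, and we cannot afford a factor of $L$ for each of its edges. Instead, we remove edges only until we reach one that is disjoint from $e$. For a set $X$ of edges, each sharing exactly one vertex with $e$, let
\begin{align*}
\alpha(X)&=\sup_\tau\E[W_e\Psi_\tau(\partial_{X+e}g,\cG''_e/X)],\\
\beta(X)&=\E\Big[W_e\sum_{t:\ e_t\cap e=\emptyset}(1+\chi_{e_t}^2)\Psi_{t-1}\big(\partial_{X+e+e_t}g,\ \cG''_e/(X+e_t)\big)\Big],
\end{align*}
where the supremum is over stopping times. Since $X\notin\cG''_e$, Lemma \ref{lem_peel} and \eqref{eq_iterate} give
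\[\alpha(X)\lesssim L\Big(\beta(X)+p^{-1}\sum_{e'}\alpha(X+e')\Big),\]
where $e'$ ranges over the edges outside $X$ that share exactly one vertex with $e$. Every member of $\cG''_e$ has at most two edges that meet $e$, so $\alpha(X)=0$ when $|X|\ge3$. Therefore
\begin{equation}\label{eq_alpha}
\Sigma''\lesssim L^3\sum_e\E\Big[W_e\sum_{t:\ e_t\cap e=\emptyset}(1+\chi_{e_t}^2)\,\Gamma_{t-1}(e,e_t)\Big],
\end{equation}
where for disjoint edges $e,e'$ we define
\[\Gamma_t(e,e')=\sum_{|X|\le2}p^{-|X|}\,\Psi_t\big(\partial_{X+e+e'}g,\ \cG''_e/(X+e')\big).\]

\paragraph*{A bound on $\Gamma$ that does not depend on $e$.}
Write $e=vv'$ and $e'=uu'$. Only sets $X$ of edges between $\{u,u'\}$ and $\{v,v'\}$ contribute to $\Gamma_t(e,e')$, so there are boundedly many terms. Let $\cS_u$ be the family of all subsets of $E_u$. Up to symmetry, the following table lists the sets $X$ that contribute. It describes $\cG''_e/(X+e')$ as a signed sum of families. The description is exact for sets disjoint from $X+e+e'$, which are the only ones that matter.
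\begin{center}
\begin{tabular}{|c|c|}
\hline
$X$ & $\cG''_e/(X+e')$\\
\hline
$\emptyset$ & $\cS_u+\cS_{u'}-\{\emptyset\}+\{\{uv,u'v\}\}+\{\{uv',u'v'\}\}$\\
$\{uv\}$ & $\cS_u+\{\{u'v\}\}$\\
$\{uv,uv'\}$ & $\cS_u$\\
$\{uv,u'v\}$ & $\{\emptyset\}$\\
\hline
\end{tabular}
\end{center}

Put $h=\partial_{X+e+e'}g$. A family in the table that consists of a single set $F$ has $|F|+|X|\le2$. By \eqref{eq_chi} and \eqref{eq_spread},
\[p^{-|X|}\Psi_t(h,\{F\})\le p^{-|X|}\chi_F^2\|\partial_Fh\|^2\lesssim p^{-2}k^2/n^4 .\]

Now consider the family $\cS_u$, which appears only when $X\subseteq\{uv,uv'\}$. In the definition of $\Psi_t(h,\cS_u)$, enlarge the outer sum to all $B$ that avoid $J_t\cap E_u$. The result is the mean of $h^2$ when the edges of $J_t\cap E_u$ keep their values and all other edges are resampled. Thus
\[\Psi_t(h,\cS_u)\le\E\big[\E[h^2\mid x_u]\ \big|\ \cT_t\big].\]
Expand
\[\partial_{\{e,e'\}}g=\sum_{Y\subseteq\{uv,uv'\}}\chi_Yg_Y,\]
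where no $g_Y$ depends on the edges $uu',uv,uv'$. Then $h=\sum_{Y\supseteq X}\chi_{Y\setminus X}g_Y$, and so $p^{-|X|}h^2\le4p^{-2}\sum_Yg_Y^2$.

Each $g_Y$ is invariant under permutations of $V\setminus\{u,u',v,v'\}$. Hence
\[\sum_Y\E[g_Y^2\mid x_u]=\zeta(d'),\]
where $d'$ is the number of positive edges among the other $n-4$ edges at $u$, and $\zeta$ is a nonnegative function. As $g$ is invariant, $\zeta$ is the same function for every choice of $u,u',v,v'$. Its mean is
\[\mu=\E[\zeta(d')]=\|\partial_{\{e,e'\}}g\|^2\lesssim k^2/n^4 .\]
Extend $\zeta$ by zero outside $\{0,\dots,n-4\}$, and let $\zeta^*(s)=\sum_{b=0}^3\zeta(s-b)$. Since $d_u-3\le d'\le d_u$, we have $\zeta(d')\le\zeta^*(d_u)$. Altogether,
\begin{equation}\label{eq_Gamma}
\Gamma_t(e,e')\lesssim\frac1{p^2}\Big(\frac{k^2}{n^4}+\sum_{u\in e'}\E[\zeta^*(d_u)\mid\cT_t]\Big).
\end{equation}

\paragraph*{Summing over $e$.}
The right hand side of \eqref{eq_Gamma} does not involve $e$. We may therefore substitute it in \eqref{eq_alpha}, drop the condition $e_t\cap e=\emptyset$, and apply \eqref{eq_W}. Once the weights are gone, each factor $1+\chi_{e_t}^2$ can be replaced by its conditional mean, which is 2. The event $u\in e_t$ is determined by $\cT_{t-1}$, and it occurs for exactly $q_u$ values of $t$. We get
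\begin{equation}\label{eq_Sigma}
\Sigma''\lesssim\frac{L^3q}{p^2}\Big(\frac{qk^2}{n^4}+\sum_u\E[q_u\zeta^*(d_u)]\Big).
\end{equation}

Let $z=\sqrt{12kL}$, which is at most $n^{1/4}$. If $s$ is $z$-typical and $0\le b\le3$, then $s=(1+o(1))pn$, and comparing binomial coefficients gives $\PP(d_u=s)\lesssim\PP(d'=s-b)$. By Lemma \ref{lem_load}, the $z$-typical values of $d_u$ contribute $O(kL^2\de n\mu)$ to $\E[q_u\zeta^*(d_u)]$.

For the other values we use the degree of $g$. By Cauchy--Schwarz, on every input
\[g_Y^2\le\|g_Y\|^2\sum_{|H|\le k}\chi_H^2\le(1+N/p)^k\|g_Y\|^2\le n^{3k}\|g_Y\|^2 .\]
So $\zeta^*\le4n^{3k}\mu$. These values of $d_u$ have total probability at most $2e^{-4kL}\le2n^{-5k}$, and $q_u\le n$, so they contribute at most $8\mu/n$.

It follows that $\E[q_u\zeta^*(d_u)]\lesssim k^3L^2\de/n^3$. Substituting this and $q\le\de n^2$ in \eqref{eq_Sigma} gives $\Sigma''\lesssim\de^2k^3L^5/p^2$, which completes the proof.
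\end{proof}

\subsection{Stars}

Theorem \ref{thm_two} says nothing about stars. For them we use the monotonicity of $f$.

\begin{lemma}\label{lem_stars}
Let $f$ be a nontrivial monotone graph property that the algorithm computes. Let $p\ge n^{-1/3}$, $\de\ge n^{-2/3}$ and $0\le\theta\le1$. Then
\[\sum_{H\ne\emptyset\text{ a star}}\theta^{|H|-1}\hat f(H)\hat S(H)\lesssim L^3\de\sqrt q .\]
\end{lemma}
\begin{proof}
If we sum over all vertices $u$ and all nonempty $H\subseteq E_u$, then single edges are counted twice and other stars once. The term of a single edge is $\de\hat f(\{e\})\ge0$. So by \eqref{eq_S}, the sum in the lemma is at most
\begin{equation}\label{eq_star}
\sum_u\sum_{e\in E_u}\E\big[\E[a_e\mid x_u]\cdot T_\theta\E[\partial_ef\mid x_u]\big].
\end{equation}
The second factor takes values in $[0,1]$ and has mean $\hat f(\{e\})$.

By symmetry, and since $a_e$ does not depend on $x_e$, the first factor equals $a(s)$. Here $s$ is the number of positive edges in $E_u\setminus\{e\}$, and $a$ is a function that does not depend on $u$ or $e$. A vertex with $d_u=s$ has $n-1-s$ negative edges, and each of them is queried with conditional probability $a(s)$. Hence $(n-1-s)a(s)\le\E[q_u\mid d_u=s]$. If $s$ is $L$-typical, Lemma \ref{lem_load} now gives $a(s)\lesssim L^3\de$. The probability that $s$ is not $L$-typical is $e^{-\Omega(L^2)}$, and always $a(s)\le1$.

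Thus \eqref{eq_star} is at most $O(L^3\de)\sum_e\hat f(\{e\})+n^2e^{-\Omega(L^2)}$, and Lemma \ref{lem_os} finishes the proof.
\end{proof}

\subsection{Monotone graph properties}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Take a symmetric algorithm that computes $f$. Adding queries if necessary, we may assume that it makes exactly $q=\de N$ queries, where $q\ge n^{4/3}$ and $q\lesssim\max\{n^{4/3},R(f)L\}$. In particular $\de\ge n^{-2/3}$. We prove that
\begin{equation}\label{eq_goal}
1\lesssim L^6\de^{7/4}n .
\end{equation}
This gives $q\gtrsim n^{10/7}/L^{24/7}$, and therefore $R(f)\gtrsim n^{10/7}/L^{31/7}\ge n^{10/7}/L^5$. We may assume that $\de\le n^{-1/2}$, as otherwise \eqref{eq_goal} is immediate. Let
\[k=\big\lfloor(p^2/\de)^{1/4}\big\rfloor .\]

If $k<4L$, then $\sqrt p\lesssim L\de^{1/4}$. By \eqref{eq_old}, $1\lesssim\de\sqrt{pq}\lesssim L\de^{7/4}n$, as required.

From now on $k\ge4L$. Then $p\ge\sqrt\de\ge n^{-1/3}$ and $k\le\de^{-1/4}\le n^{1/6}$, so Theorem \ref{thm_two} and Lemma \ref{lem_stars} apply. We use Lemma \ref{lem_osss} with $\eps=2L/k$ and $\theta=1-\eps$. Note that $\theta^k\le n^{-2}$.

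We first record how bounds on what the algorithm learns turn into bounds on $f$. Let $\cH$ be a family of nonempty sets that is closed under permutations of $V$, and let $\lambda\ge n^{-20}$. Suppose that $\|\E[g\mid\cT]\|\le\lambda\|g\|$ for every invariant $g$ whose Fourier coefficients vanish outside $\cH$. We claim that
\begin{equation}\label{eq_family}
\sum_{H\in\cH}\hat f(H)^2\le4\lambda^2\qquad\text{and}\qquad\sum_{H\in\cH}\theta^{|H|-1}\hat f(H)\hat S(H)\le2\lambda^2\sqrt q .
\end{equation}
Indeed, let $g_0=\sum_{H\in\cH}\hat f(H)\chi_H$ and $g_1=\sum_{H\in\cH}\theta^{|H|-1}\hat f(H)\chi_H$. Both are invariant. The output $\psi$ is determined by $\cT$, so
\[\|g_0\|^2=\E[g_0f]\le\E[g_0\psi]+n^{-20}\|g_0\|\le2\lambda\|g_0\| .\]
This is the first inequality. The sum $\sum_t\chi_{e_t}$ is also determined by $\cT$, so by \eqref{eq_S},
\[\E[g_1S]=\E\Big[\E[g_1\mid\cT]\sum_t\chi_{e_t}\Big]\le\lambda\|g_1\|\sqrt q\le2\lambda^2\sqrt q .\]
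This is the second inequality.

Consider the left hand side of Lemma \ref{lem_osss}. By Corollary \ref{cor_ss} and \eqref{eq_family}, the nonempty sets with at most $k$ edges have $\sum\hat f(H)^2\le4\de k^2\le4\sqrt\de=o(1)$. All larger sets have $\theta^{|H|}\le n^{-2}$. So the left hand side is $\frac14-o(1)$.

To bound $Q_\theta$, partition the nonempty sets $H$ into four types.
\begin{enumerate}
\item \textbf{Stars.} By Lemma \ref{lem_stars}, they contribute $O(L^3\de\sqrt q)$.
\item \textbf{Triangles.} By Corollary \ref{cor_ss} with degree 3, we may take $\lambda^2=9\de$ in \eqref{eq_family}. They contribute $O(\de\sqrt q)$.
\item \textbf{Sets with two disjoint edges and at most $k$ edges.} We have $\de k^4/p^2\le1$, so by Theorem \ref{thm_two} we may take $\lambda^2=O(L^5\de)$. They contribute $O(L^5\de\sqrt q)$.
\item \textbf{Sets with two disjoint edges and more than $k$ edges.} By Cauchy--Schwarz, they contribute at most $\theta^k\|f\|\,\|S\|\le n^{-2}\sqrt q$.
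\end{enumerate}
Hence $Q_\theta\lesssim L^5\de\sqrt q$. Since $k\gtrsim\sqrt p\,\de^{-1/4}$ and $\sqrt q\le\sqrt\de\,n$, Lemma \ref{lem_osss} gives
\[1\lesssim\frac Lk\cdot\sqrt p\cdot L^5\de\sqrt q\lesssim L^6\de^{7/4}n .\]
This proves \eqref{eq_goal}.
\end{proof}

\begin{appendices}

\section{Proof of Lemma \ref{lem_load}}\label{app_load}

\begin{proof}
Let $r=s/(n-1)$ and $m=\lfloor n/(Lz^2)\rfloor$, so that $1\le m\le(n-1)/2$. List the values of the edges of $E_u$ in the order in which they are queried, followed by the unqueried ones in a fixed order. Fix the coins and the edges outside $E_u$. The map from $x_u$ to this list is then a bijection that preserves the number of ones. For $j\le m$, the event $q_u\ge j$ is determined by the first $m$ entries of the list.

We compare three distributions of the list. Under $\PP_p$ and $\PP_r$, the entries are independent and equal 1 with probability $p$ and $r$ respectively. Under $\PP^{(s)}$, the list is uniform among those with $s$ ones. The true distribution is $\PP_p$, and given $d_u=s$ it is $\PP^{(s)}$.

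First, consider a fixed assignment to the first $m$ entries that has $i$ ones. The ratio of its probabilities under $\PP^{(s)}$ and $\PP_r$ is
\[\frac{\PP(\mathrm{Bin}(n-1-m,r)=s-i)}{\PP(\mathrm{Bin}(n-1,r)=s)} .\]
The numerator is $O((nr(1-r))^{-1/2})$. The denominator is $\Omega((nr(1-r))^{-1/2})$, because $s$ is the mean. So the ratio is $O(1)$.

Second, write the likelihood ratio of $\PP_r$ to $\PP_p$ on a single entry as $1+\eta$. Under $\PP_p$,
\[\E[\eta]=0,\qquad\E[\eta^2]=\frac{(r-p)^2}{p(1-p)}\le\frac{2z^2}{n-1},\qquad|\eta|\le\frac{z}{\sqrt{p(n-1)}}\le\frac1L .\]
Hence $\E[(1+\eta)^L]\le\E[e^{L\eta}]\le1+2L^2z^2/(n-1)$. The likelihood ratio on $m$ entries therefore has $L$-th moment at most $e^{3L}$. By H\"older's inequality, every event $A$ that is determined by the first $m$ entries satisfies
\[\PP_r(A)\le e^3\,\PP_p(A)^{1-1/L}\lesssim\PP_p(A)+n^{-2}.\]

Combine the two comparisons, and average over the coins and the edges outside $E_u$. For every $j\le m$ we get
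\[\PP(q_u\ge j\mid d_u=s)\lesssim\PP(q_u\ge j)+n^{-2}.\]
Summing over $j$ gives $\E[\min\{q_u,m\}\mid d_u=s]\lesssim\de n+1/n\lesssim\de n$. The lemma follows, since $q_u\le(n/m)\min\{q_u,m\}$ and $n/m\lesssim Lz^2$.
\end{proof}

\section{Proof of Lemma \ref{lem_weight}}\label{app_weight}

\begin{proof}
Let $\gamma=1-1/L$ and $\varphi(w)=w^\gamma$. For $n^{-2}\le w\le2$ we have $w/2\le\varphi(w)\le4w$. For $w,w'>0$ let
\[D(w,w')=\varphi(w)+\varphi'(w)(w'-w)-\varphi(w')\ge0 .\]
We claim that
\begin{equation}\label{eq_gap}
(\varphi(w')-\varphi(w))^2\le4L\cdot D(w,w')\,(\varphi(w)+\varphi(w')).
\end{equation}
By homogeneity we may take $w=1$. Put $y=\max\{1,w'\}$. Taylor's theorem gives
\[D(1,w')\ge\tfrac12\gamma(1-\gamma)\,y^{\gamma-2}(w'-1)^2\ge\tfrac1{4L}\,y^{\gamma-2}(w'-1)^2 .\]
In addition, $|\varphi(w')-1|\le y^{\gamma-1}|w'-1|$ and $y^\gamma\le1+\varphi(w')$. These three inequalities imply \eqref{eq_gap}.

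For real numbers $M$ and $b$, \eqref{eq_gap} and the inequality of arithmetic and geometric means give
\[2Mb\,(\varphi(w')-\varphi(w))\le M^2D(w,w')+4Lb^2(\varphi(w)+\varphi(w')).\]
Expanding the square, we conclude that
\begin{align*}
(M+b)^2\varphi(w')\le{}&M^2\varphi(w)+2Mb\,\varphi(w)+M^2\varphi'(w)(w'-w)\\
&+5Lb^2(\varphi(w)+\varphi(w')).
\end{align*}

Let $M_t=\sum_{i\le t}c_i\chi_{e_i}$ and $w_t=\E[W\mid\cT_t]$. Apply the last inequality with $M=M_{t-1}$, $b=c_t\chi_{e_t}$, $w=w_{t-1}$ and $w'=w_t$. The second and third terms on the right have mean zero given $\cT_{t-1}$. For the last term,
\[\E[b^2\varphi(w_{t-1})]\le4\E[c_t^2w_{t-1}]=4\E[c_t^2W],\qquad\E[b^2\varphi(w_t)]\le4\E[c_t^2\chi_{e_t}^2W].\]
Summing over $t$, and using $M_0=0$ and $w_q=W$,
\[\tfrac12\E[WM_q^2]\le\E[M_q^2\varphi(W)]\le20L\cdot\E\Big[W\sum_t(1+\chi_{e_t}^2)c_t^2\Big].\qedhere\]
\end{proof}

\end{appendices}

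\end{document}
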